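\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\proof}{{\it Proof.\ }}
\newcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Thermodynamics of periodic quantum Toda chains with many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
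\maketitle

\begin{abstract}
\noindent We prove that the asymptotic Bethe ansatz, which Sutherland applied to the periodic quantum Toda chain in 1978, gives the exact thermodynamics of this chain. At every temperature and every mean distance between neighbors, the free energy per particle of the chain with $N$ particles equals the minimum of the Yang--Yang functional up to an error $O(N^{-1}\log N)$. The thermal averages of all conserved charges, divided by $N$, converge to the moments of the minimizing density. The ground state energy per particle converges to the value given by Sutherland's integral equation. The proof discretizes a linear pressure profile with mesh size $N^{-1}$. This turns the limit $N\to\infty$ into a semiclassical limit for an operator of Toeplitz type.
\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the periodic quantum Toda chain in equilibrium, in the limit where the number $N$ of its particles tends to infinity. Its Hamiltonian is
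\[
H_N=\frac12\sum_{j=1}^Np_j^2+\sum_{j=1}^Ne^{q_j-q_{j+1}},\qquad p_j=-i\partial_{q_j},\qquad q_{N+1}=q_1+N\ell .
\]
The mean distance $\ell\in\R$ between neighbors is called the stretch. It may be negative, as the particles are distinguishable and can pass each other. Setting Planck's constant equal to one is no restriction: the chain with Planck constant $\hbar$ and stretch $\ell$ is unitarily equivalent to $\hbar^2H_N$ with stretch $\ell+2\log\hbar$. The center of mass is a free particle. After its removal $H_N$ acts on the hyperplane $\sum q_j=0$ and has discrete spectrum. We denote the lowest eigenvalue of this reduced operator by $E_N(\ell)$ and its partition function by
\[
Z_N(\beta,\ell)=\Tr e^{-\beta H_N},\qquad\beta>0 .
\]

The chain is integrable. Let $\mathcal M$ run over all sets of pairwise disjoint bonds $\{j,j+1\}$ of the ring $\mathbb Z/N\mathbb Z$ and put
\begin{equation}\label{transfer}
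t_N(\lambda)=\sum_{\mathcal M}\ \prod_{\{j,j+1\}\in\mathcal M}\big(-e^{q_j-q_{j+1}}\big)\prod_{j\text{ not covered by }\mathcal M}(\lambda-p_j).
\end{equation}
The coefficients of this polynomial commute \cite{Sk}. The conserved charges $Q_n$ are the power sums of its roots, that is,
\begin{equation}\label{charges}
\log\big(\lambda^{-N}t_N(\lambda)\big)=-\sum_{n\ge1}\frac{Q_n}{n\lambda^n}
\end{equation}
as formal series. Thus $Q_1$ is the total momentum and $Q_2=2H_N$.

Two Toda particles whose momenta differ by $k$ scatter with the phase $\theta(k)=2\arg\Gamma(1+ik)$. Sutherland \cite{Su} proposed to find the roots $k_j$ of the eigenvalues of $t_N$ from the equations
\begin{equation}\label{ABA}
N\ell\,k_j+\sum_{i=1}^N\theta(k_j-k_i)=2\pi I_j,\qquad1\le j\le N,
\end{equation}
with distinct integers or half-integers $I_j$. This is the asymptotic Bethe ansatz. It treats the particles as if they were far apart, which is not the case at any fixed $\ell$, and it does not reproduce the spectrum for finite $N$ \cite{Ma,SS}. It has nevertheless been expected to give the correct thermodynamics. Our aim is to prove this.

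To formulate the prediction, let $\psi=\Gamma'/\Gamma$ and
\[
\kappa(k)=\theta'(k)=2\operatorname{Re}\psi(1+ik).
\]
A {\em Bethe pair} of stretch $\ell$ consists of two measurable functions $\rho,\rho^h\ge0$ on $\R$, the densities of roots and of holes, such that
\begin{equation}\label{pair}
2\pi(\rho+\rho^h)=\ell+\kappa*\rho,\qquad\int\rho\,dk=1,\qquad\int k^2\rho\,dk<\infty .
\end{equation}
The first equation is the continuum form of \eqref{ABA}. The energy and the entropy of the pair are $\cE(\rho)=\frac12\int k^2\rho\,dk$ and
\[
\cS(\rho,\rho^h)=\int\big((\rho+\rho^h)\log(\rho+\rho^h)-\rho\log\rho-\rho^h\log\rho^h\big)\,dk\ \ge0 .
\]
Following Yang and Yang \cite{YY}, one expects the free energy to be the minimum of $\beta\cE-\cS$. For $P>0$, which stands for $\beta$ times the pressure, the associated Yang--Yang equations are
\begin{equation}\label{YY}
\eps=\frac\beta2k^2-\mu-\kappa*u,\qquad u=\frac1{2\pi}\log(1+e^{-\eps}),\qquad\int u\,dk=P .
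\end{equation}
The unknowns are $\mu\in\R$ and a continuous function $\eps=\frac\beta2k^2+O(\log(2+|k|))$.

\begin{theorem}\label{thmF}
Let $\beta>0$ and $\ell\in\R$. Among the Bethe pairs of stretch $\ell$ the functional $\beta\cE-\cS$ has a unique minimizer $(\rho,\rho^h)$, and
\begin{equation}\label{free}
-\frac1N\log Z_N(\beta,\ell)=\beta\cE(\rho)-\cS(\rho,\rho^h)+O\Big(\frac{\log N}N\Big).
\end{equation}
The minimizer is found as follows. For every $P>0$ the system \eqref{YY} has a unique solution $(\eps_P,\mu(P))$, and $\mu'$ is a decreasing bijection from $(0,\infty)$ to $\R$. If $\mu'(P)=\ell$, then $\rho^h/\rho=e^{\eps_P}$ and the minimum equals $\mu(P)-P\ell$.
\end{theorem}

Our second result is Sutherland's formula for the ground state energy.

\begin{theorem}\label{thmG}
For every $\ell\in\R$ there is exactly one $B>0$ for which the equations
\begin{equation}\label{Suth}
2\pi\rho(k)-\int_{-B}^B\kappa(k-k')\rho(k')\,dk'=\ell\quad(|k|\le B),\qquad\int_{-B}^B\rho\,dk=1
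\end{equation}
have a solution in $L^2(-B,B)$. This solution is unique and positive, and
\[
\lim_{N\to\infty}\frac{E_N(\ell)}N=\frac12\int_{-B}^Bk^2\rho(k)\,dk .
\]
\end{theorem}

The third result shows that the minimizer in Theorem \ref{thmF} does describe the roots of $t_N$. Let $K(q,q')$ be the kernel of $e^{-\beta H_N}$ on $L^2(\R^N)$. The thermal average of a translation invariant differential operator $Q$ is
\[
\langle Q\rangle_N=\int(QK)(q,q)\,dq\Big/\int K(q,q)\,dq ,
\]
where $Q$ acts on the first variable and both integrals are over $\sum q_j=0$.

\begin{theorem}\label{thmQ}
Let $\beta>0$, $\ell\in\R$, and let $\rho$ be as in Theorem \ref{thmF}. For every $n\ge1$,
\[
\frac1N\langle Q_n\rangle_N=\int k^n\rho(k)\,dk+O(N^{-1/2}).
\]
\end{theorem}

\begin{remark}
No parameter is assumed to be small or large. The theorems make no claim about individual excited eigenvalues or about generalized Gibbs ensembles, and Theorem \ref{thmQ} is proved only at positive temperature.
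\end{remark}

{\em Outline of the proofs of Theorems \ref{thmF}--\ref{thmQ}:}
The strategy has a parallel in the work of Bambusi, Kappeler and Paul \cite{BKP} on the classical chain. They sample fixed profiles with mesh size $N^{-1}$ and express the quantities of interest by exact spectral formulas. Building on \cite{BGPU}, they then regard $N\to\infty$ as a semiclassical limit for a Toeplitz operator with Planck constant $N^{-1}$. For the quantum chain our profile is a linear pressure ramp, the choice made by Spohn \cite{Sp1} in the classical case.

Let $H_N^o$ be the open chain, obtained by deleting the bond $\{N,1\}$, and let $K^o$ be the kernel of $e^{-\beta H_N^o}$ on $L^2(\R^N)$. For $P>0$ set
\begin{equation}\label{ramp}
s=\frac PN,\qquad w_N(q)=\exp\Big(-s\sum_{j=1}^Nq_j-e^{-q_1}\Big),\qquad\cZ_N(P)=\int_{\R^N}K^o(q,q)\,w_N(q)\,dq .
\end{equation}
Since $s\sum q_j=Pq_1+\sum_{j<N}P(1-\frac jN)(q_{j+1}-q_j)$, the $j$th bond is under the pressure $P(1-j/N)$. For this profile the Whittaker transform gives a determinantal formula.

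\begin{theorem}\label{thmD}
Let $C_s(k)=\frac1{2\pi(s+ik)}$. For all $N\ge2$ and $\beta,P>0$,
\begin{equation}\label{det}
\cZ_N(P)=\frac1{N!}\int_{\R^N}\det\big(C_s(k_i-k_j)\big)\exp\Big(-\frac\beta2|k|^2+\frac s2\sum_{i,j}\kappa(k_i-k_j)+R_N(k)\Big)dk
\end{equation}
with a real function $R_N$ satisfying $|R_N|\le P^2$.
\end{theorem}

Convolution with $C_s$ is the quantization of the symbol $e^{-x}1_{x>0}$ with Planck constant $s$. The limit $s\to0$ of the determinant produces the Fermi factor in \eqref{YY}, and the double sum produces the scattering term.

Theorem \ref{thmD} is proved in Section \ref{spec}, and the equations \eqref{pair} and \eqref{YY} are solved in Section \ref{bethe}. We then compute the asymptotics of $\cZ_N(P)$ twice: from \eqref{det} in Section \ref{semi}, and from the Feynman--Kac formula in Section \ref{slow}. The second computation gives the average of the free energy of homogeneous chains over the pressures in $(0,P)$. Differentiating the resulting identity in $P$ proves Theorems \ref{thmF} and \ref{thmQ} (Section \ref{end}). Theorem \ref{thmG} is derived in Section \ref{ground}.

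\medskip

{\em Related work:}
The ground state predicted in \cite{Su} was studied further by Mertens \cite{Me}, and the Yang--Yang equations of the chain by Hader and Mertens \cite{HM}. See \cite{Sp2} for a recent account, including their role in generalized hydrodynamics. These works take \eqref{ABA} as their starting point. Numerical comparisons with the true spectrum are in \cite{Ma,SS}. We know of no earlier proof of any of Theorems \ref{thmF}--\ref{thmQ}.

For fixed $N$ the spectrum is determined by the quantization conditions of Gutzwiller \cite{Gu}, developed in \cite{Sk,PG,KL,An}. Nekrasov and Shatashvili \cite{NS} and Kozlowski and Teschner \cite{KT} rewrote them by means of a nonlinear integral equation. That equation concerns single eigenvalues and is different from \eqref{YY}. We use none of these conditions. For the $\delta$-Bose gas the Yang--Yang formula was proved by Dorlas, Lewis and Pul\'e \cite{DLP}, but there the Bethe equations are exact in finite volume.

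Much more is known about the classical chain. Spohn \cite{Sp1} computed its generalized free energy by observing that a linear pressure ramp turns the Lax matrix into the Dumitriu--Edelman model \cite{DE}. Large deviation principles were proved in \cite{GM,GGKL} and a hydrodynamic limit in \cite{AN}. In our argument an integral identity of Stade \cite{St} takes the place of the Dumitriu--Edelman theorem. This identity and Cauchy's determinant are familiar tools in the theory of directed polymers \cite{OC,OSZ,BCR}.

\section{Spectral formulas}\label{spec}

This section collects the known facts on the open chain that we need and derives Theorem \ref{thmD} from them. Let $t_N^o$ and $Q_n^o$ be defined by \eqref{transfer} and \eqref{charges} with the bond $\{N,1\}$ deleted. We write $k_{ij}=k_i-k_j$.

\begin{proposition}\label{whit}
There are smooth functions $\Psi_k(q)$ of $q\in\R^N$, depending continuously and symmetrically on $k\in\R^N$, such that $|\Psi_k|\le\Psi_0$ and the following holds.

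{\rm(i)} $t_N^o(\lambda)\Psi_k=\prod_j(\lambda-k_j)\,\Psi_k$.

{\rm(ii)} The map $f\mapsto\int f\,\overline{\Psi_k}\,dq$ is unitary from $L^2(\R^N)$ onto the symmetric functions in $L^2(\R^N,S_N(k)dk)$, where
\[
S_N(k)=\frac1{(2\pi)^NN!}\prod_{i\ne j}\frac1{\Gamma(ik_{ij})} .
\]

{\rm(iii)} For $s>0$,
\[
\int_{\R^N}|\Psi_k(q)|^2\exp\Big(-s\sum_jq_j-e^{-q_1}\Big)dq=\prod_{i,j}\Gamma(s+ik_{ij}).
\]
\end{proposition}

These are the class one Whittaker functions. In the notation of \cite{OC}, $\Psi_k(q)=\psi_{-ik}(-q)$. The bound by $\Psi_0$ is immediate from Givental's integral representation. For (i) see \cite{KL,GKLO}, and for the Plancherel theorem (ii) see \cite{KL,Ko,OC}. Item (iii) is Stade's identity \cite{St}, which appears in this normalization in \cite{OC,OSZ}.

\medskip

{\it Proof of Theorem \ref{thmD}.} By (i), $H_N^o\Psi_k=\frac12|k|^2\Psi_k$. As $H_N^o$ is essentially self-adjoint on $C_c^\infty$, (ii) gives
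\begin{equation}\label{heat}
K^o(q,q')=\int e^{-\beta|k|^2/2}\,\Psi_k(q)\overline{\Psi_k(q')}\,S_N(k)\,dk .
\end{equation}
The integral converges because $S_N$ grows at most exponentially. By (iii) and Tonelli's theorem,
\[
\cZ_N(P)=\int e^{-\beta|k|^2/2}\prod_{i,j}\Gamma(s+ik_{ij})\,S_N(k)\,dk .
\]
Using $\Gamma(1+z)=z\Gamma(z)$ we write
\[
\frac{\prod_{i,j}\Gamma(s+ik_{ij})}{\prod_{i\ne j}\Gamma(ik_{ij})}
=\frac{\prod_{i<j}k_{ij}^2}{\prod_{i,j}(s+ik_{ij})}\ \prod_{i,j}\Big|\frac{\Gamma(1+s+ik_{ij})}{\Gamma(1+ik_{ij})}\Big| .
\]
The first factor on the right is the Cauchy determinant $\det\big((s+ik_{ij})^{-1}\big)$. Since $|\psi'(z)|\le\pi^2/6$ for $\operatorname{Re}z\ge1$, the number
\[
\log\Big|\frac{\Gamma(1+s+ik)}{\Gamma(1+ik)}\Big|=\int_0^s\operatorname{Re}\psi(1+\tau+ik)\,d\tau
\]
differs from $\frac s2\kappa(k)$ by at most $s^2$. There are $N^2$ such terms, and $N^2s^2=P^2$. \qed

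The integrand of \eqref{det} is nonnegative. Let $\mathcal G_N$ be the probability measure on $\R^N$ proportional to it.

\begin{corollary}\label{corQ}
For every $n\ge1$,
\begin{equation}\label{rampQ}
\frac1{\cZ_N(P)}\int(Q_n^oK^o)(q,q)\,w_N(q)\,dq=\int\sum_jk_j^n\ d\mathcal G_N .
\end{equation}
\end{corollary}

\proof By $|\Psi_k|\le\Psi_0$ and interior elliptic estimates, the $q$-derivatives of $\Psi_k$ grow at most polynomially in $k$, locally uniformly in $q$. So \eqref{heat} may be differentiated under the integral. By (i), $Q_n^o\Psi_k=\sum_jk_j^n\,\Psi_k$. Now repeat the preceding proof, using Fubini's theorem. \qed

\section{Solutions of the Bethe ansatz equations}\label{bethe}

We write $(f,g)=\int fg\,dk$, also when $f$ is a measure. The kernel $\kappa$ is smooth and even, $\kappa'$ is bounded, and $\kappa(k)=2\log(2+|k|)+O(1)$. Gauss' formula for $\psi$ reads
\[
\kappa(k)=\kappa(0)+2\int_0^\infty\frac{1-\cos kt}{e^t-1}\,dt .
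\]
It has two consequences. If $\nu$ is a signed measure of total mass zero with finite first moment, then
\begin{equation}\label{D}
D(\nu):=-(\nu,\kappa*\nu)=2\int_0^\infty\frac{|\hat\nu(t)|^2}{e^t-1}\,dt\ \ge0 .
\end{equation}
Secondly, convolution with $\chi(k)=\frac1{\pi(1+k^2)}$ multiplies $\cos kt$ by $e^{-|t|}$. Hence
\begin{equation}\label{chi}
\chi*\kappa=\kappa+2\pi\chi .
\end{equation}

Call $\vartheta:\R\to[0,1]$ a {\em filling} if it is measurable, not almost everywhere zero, and bounded by $Ce^{-ck^2}$ for some $c,C>0$. Let $\mathcal H_\vartheta$ be the Hilbert space of real functions which vanish where $\vartheta=0$ and satisfy $\|\rho\|^2=\int\rho^2/\vartheta<\infty$. On this space the form
\[
\fq(\rho,\rho')=2\pi\int\frac{\rho\rho'}\vartheta\,dk-(\rho,\kappa*\rho')
\]
is bounded, by the Cauchy--Schwarz inequality.

\begin{lemma}\label{linear}
{\rm(i)} For $m\in\R$ and continuous $h$ of polynomial growth there is exactly one $(\rho,\ell)\in\mathcal H_\vartheta\times\R$ with
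\begin{equation}\label{lin}
2\pi\rho=\vartheta\,(\ell+\kappa*\rho+h),\qquad\int\rho\,dk=m .
\end{equation}

{\rm(ii)} Let $(\rho_\vartheta,\ell_\vartheta)$ be the solution for $h=0$ and $m=1$. Then $\sigma=\frac1{2\pi}(\ell_\vartheta+\kappa*\rho_\vartheta)$ is strictly positive, so that $(\vartheta\sigma,(1-\vartheta)\sigma)$ is a Bethe pair of stretch $\ell_\vartheta$. Moreover $\rho_\vartheta$ is the unique minimizer of $\fq(\rho,\rho)$ subject to $\int\rho=1$, and the minimum is $\ell_\vartheta$.

{\rm(iii)} If fillings $\vartheta_j$ with a common Gaussian bound converge almost everywhere to a filling $\vartheta$, then $\ell_{\vartheta_j}\to\ell_\vartheta$ and all moments of $\rho_{\vartheta_j}$ converge to those of $\rho_\vartheta$.
\end{lemma}

\proof (i) The first equation in \eqref{lin} says that $\fq(\rho,\rho')=(\ell+h,\rho')$ for all $\rho'\in\mathcal H_\vartheta$. By \eqref{D}, $\fq(\nu,\nu)\ge2\pi\|\nu\|^2$ on the hyperplane $\int\nu=0$. The Lax--Milgram lemma on this hyperplane gives (i), and also the last sentence of (ii).

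(ii) The function $\sigma$ is continuous. It equals $\frac1\pi\log(2+|k|)+O(1)$ because $\int\rho_\vartheta=1$, and so it attains its minimum $\sigma_0$. By \eqref{chi}, $\chi*\sigma=\sigma+\chi*\rho_\vartheta$, that is,
\[
\sigma=\chi*\big((1-\vartheta)\sigma\big).
\]
Suppose $\sigma_0\le0$. Then $(1-\vartheta)\sigma\ge\sigma_0$ everywhere, with strict inequality for large $|k|$. This gives $\sigma>\sigma_0$ everywhere, a contradiction.

(iii) Let $\rho_0=\vartheta/\int\vartheta$ and $\nu=\rho_\vartheta-\rho_0$. Then $2\pi\|\nu\|^2\le\fq(\nu,\nu)=-\fq(\rho_0,\nu)$. Applied to $\vartheta_j$, this shows that $f_j=\rho_{\vartheta_j}/\sqrt{\vartheta_j}$ is bounded in $L^2$ and that $\ell_{\vartheta_j}$ is bounded. Take a subsequence along which $f_j\rightharpoonup f$ and $\ell_{\vartheta_j}\to\ell$, and let $\rho=\sqrt\vartheta f$. Since $k^n\sqrt{\vartheta_j}$ converges strongly in $L^2$, the moments of $\rho_{\vartheta_j}$ converge to those of $\rho$. For the same reason $\kappa*\rho_{\vartheta_j}\to\kappa*\rho$ pointwise, with a common logarithmic bound. Hence $(\rho,\ell)$ solves \eqref{lin} for $\vartheta$, and uniqueness completes the proof. \qed

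To solve \eqref{YY} we introduce
\[
\Lambda(\eps)=\frac1{2\pi}\int_0^\infty\log(1+e^{-\eps-x})\,dx,\qquad\Phi(y)=\int_0^y\log(e^{2\pi x}-1)\,dx .
\]
These convex functions are conjugate in the sense that
\begin{equation}\label{young}
\Phi(y)+\eps y+\Lambda(\eps)\ge0,\quad\text{with equality iff }\ 2\pi y=\log(1+e^{-\eps}).
\end{equation}
Let $F(P)$ be the infimum of
\[
\cF(u)=\int\Big(\frac\beta2k^2u+\Phi(u)\Big)dk-\frac12(u,\kappa*u)
\]
over all $u\ge0$ with $\int u=P$ and finite second moment.

\begin{proposition}\label{propYY}
For every $P>0$ the system \eqref{YY} has a unique solution $(\eps_P,\mu(P))$. The corresponding function $u_P$ minimizes $\cF$, and
\begin{equation}\label{Fvalue}
F(P)=P\mu(P)+\frac12(u_P,\kappa*u_P)-\int\Lambda(\eps_P)\,dk .
\end{equation}
With $\vartheta_P=(1+e^{\eps_P})^{-1}$ and $\rho_P=\rho_{\vartheta_P}$ one has, for all $n\ge0$,
\begin{equation}\label{deriv}
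\mu'(P)=\ell_{\vartheta_P},\qquad\frac d{dP}\int k^nu_P\,dk=\int k^n\rho_P\,dk .
\end{equation}
\end{proposition}

\proof By Lemma \ref{exist}, $\cF$ has a minimizer and it solves \eqref{YY}. Formula \eqref{Fvalue} follows from the case of equality in \eqref{young}.

Consider any two solutions, with parameters $P$ and $P'$, and denote differences by $\delta$. The derivative of $\log(1+e^{-\eps})$ is $-(1+e^\eps)^{-1}$. Therefore
\[
2\pi\,\delta u=-\bar\vartheta\,\delta\eps=\bar\vartheta\,(\delta\mu+\kappa*\delta u),\qquad\bar\vartheta=\int_0^1\frac{d\tau}{1+e^{\eps+\tau\delta\eps}} .
\]
Here $\bar\vartheta$ is a filling and $\delta u\in\mathcal H_{\bar\vartheta}$. By Lemma \ref{linear}(i),
\[
\delta u=\delta P\cdot\rho_{\bar\vartheta},\qquad\delta\mu=\delta P\cdot\ell_{\bar\vartheta}.
\]
For $\delta P=0$ this proves uniqueness. By Lemma \ref{linear}(ii), $u_P$ increases with $P$ and $\|\delta u\|_{L^1}=|\delta P|$. So $\bar\vartheta\to\vartheta_P$ almost everywhere as $P'\to P$, and $\bar\vartheta\le\vartheta_{P+1}$ for $P'\le P+1$. Lemma \ref{linear}(iii) now gives \eqref{deriv}. \qed

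The next statement is the usual duality argument of the Yang--Yang formalism.

\begin{proposition}\label{dual}
Let $\ell=\mu'(P)$. Every Bethe pair of stretch $\ell$ satisfies
\[
\beta\cE(\rho)-\cS(\rho,\rho^h)\ge\mu(P)-P\ell .
\]
Equality holds for exactly one pair, which has $\rho=\rho_P$ and $\rho^h=e^{\eps_P}\rho_P$.
\end{proposition}

\proof For $x,y\ge0$ and $\eps\in\R$,
\[
(x+y)\log(x+y)-x\log x-y\log y\le\eps x+(x+y)\log(1+e^{-\eps}),
\]
with equality iff $y=e^\eps x$. We integrate this with $x=\rho$, $y=\rho^h$, $\eps=\eps_P$, and use \eqref{pair} and \eqref{YY}:
\[
\cS\le(\eps_P,\rho)+(u_P,\ell+\kappa*\rho)=P\ell+(\eps_P+\kappa*u_P,\rho)=P\ell+\beta\cE-\mu(P).
\]
Equality means $\rho=\vartheta_P(\rho+\rho^h)$. In that case $\rho\in\mathcal H_{\vartheta_P}$ solves \eqref{lin} with $h=0$ and $m=1$, so $\rho=\rho_P$. Conversely, the pair of Lemma \ref{linear}(ii) for $\vartheta_P$ has stretch $\ell$ by \eqref{deriv} and gives equality. \qed

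\section{Asymptotics of the determinants}\label{semi}

We also write $C_s$ for convolution with the function $C_s$. As
\[
C_s(k)=\frac1{2\pi}\int_0^\infty e^{-sy}e^{-iky}\,dy ,
\]
this operator is a Fourier multiplier with $0\le C_s\le1$ and $C_s^j=C_{js}$. Let $\eps$ be continuous with $\eps\ge ck^2-C$ for some $c>0$, and put $v=e^{-\eps/2}$. Then $A_s[\eps]=vC_sv$ is a nonnegative trace class operator on $L^2(\R)$. The following is a limit theorem of Szeg\H o type, cf.\ \cite{KMS}.

\begin{lemma}\label{szego}
$\displaystyle\lim_{s\to0}\,s\log\det(1+A_s[\eps])=\int\Lambda(\eps(k))\,dk$.
\end{lemma}

\proof In the Hilbert--Schmidt norm we have $\|C_sv\|_2^2=O(s^{-1})$, and for bounded $f\in L^2$
\[
\|[C_s,f]\|_2^2=\frac1{4\pi^2s}\int\|f-f(\cdot+sy)\|_{L^2}^2\,\frac{dy}{1+y^2}=o(s^{-1}).
\]
Fix $n\ge1$ and let $T_j=\Tr\big(v^{2j-1}C_s^j(v^2C_s)^{n-j}v\big)$ for $1\le j\le n$. Then $T_1=\Tr A_s^n$ and $T_n=\frac1{2\pi ns}\int v^{2n}dk$. For $j<n$,
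\[
T_j-T_{j+1}=\Tr\big(v^{2j-1}\,[C_{js},v^2]\,C_s(v^2C_s)^{n-j-1}v\big)=o(s^{-1}),
\]
since the product contains a commutator and ends with $C_sv$. Hence
\[
s\Tr\varphi(A_s)\to\frac1{2\pi}\int_\R\int_0^\infty\varphi(e^{-\eps(k)-x})\,dx\,dk
\]
for every polynomial $\varphi$ with $\varphi(0)=0$. The spectrum of $A_s$ lies in $[0,\sup v^2]$ and $s\Tr A_s$ is constant. It remains to approximate $z^{-1}\log(1+z)$ uniformly on this interval by polynomials. \qed

\begin{proposition}\label{propS}
Let $P>0$ and $s=P/N$. As $N\to\infty$,
\[
s\log\cZ_N(P)\to-F(P),\qquad\int s\sum_jf(k_j)\,d\mathcal G_N\to\int fu_P\,dk
\]
for every bounded continuous function $f$.
\end{proposition}

\proof Write $\eps,u,\mu$ for $\eps_P,u_P,\mu(P)$, let $A=A_s[\eps]$, and put $\fm=s\sum_j\delta_{k_j}$. Consider the point process in which a configuration of $M$ points has the density
\[
\frac{\det\big(A(k_i,k_j)\big)_{i,j\le M}}{M!\,\det(1+A)} .
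\]
Let $\pi_M$ be the probability of $M$ points, and let $\mathbb P_N$ be the process conditioned on $M=N$.

{\em Step 1: the unconditioned process.} For bounded continuous real $f$, the expectation of $\exp(\tau\sum f(k_j))$ is $\det(1+A_s[\eps-\tau f])/\det(1+A)$. By Lemma \ref{szego}, $s$ times its logarithm tends to $\int(\Lambda(\eps-\tau f)-\Lambda(\eps))\,dk$. The derivative of this limit at $\tau=0$ is $(u,f)$. By the exponential Chebyshev inequality, for every $\eta>0$ there is $c>0$ such that for large $N$
\begin{equation}\label{conc}
\operatorname{Prob}\big(|(\fm-u,f)|>\eta\big)\le e^{-cN}.
\end{equation}

{\em Step 2: $\log\pi_N=o(N)$.} Let $0<\eta\le1$ and apply Step 1 with $f=1$ to the processes defined by $\eps\mp\eta$. There $sM$ concentrates at a value larger, respectively smaller, than $P$. So there are integers $M_-<N<M_+\le CN$ which have probability at least $(CN)^{-1}$ in the respective process. Replacing $\eps$ by $\eps\mp\eta$ changes these probabilities by at most a factor $e^{C\eta N}$, because $\Tr A=O(N)$. Hence $\pi_{M_\pm}\ge(CN)^{-1}e^{-C\eta N}$. The $\pi_M$ are proportional to the elementary symmetric functions of the eigenvalues of $A$, so they form a log-concave sequence. Thus $\pi_N\ge\min\pi_{M_\pm}$, and $\eta$ was arbitrary. In particular \eqref{conc} also holds for $\mathbb P_N$.

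{\em Step 3: $\E_ND(\fm-u)\to0$,} where $\E_N$ is the expectation for $\mathbb P_N$. By Jensen's inequality, Lemma \ref{szego} and Step 2,
\[
\frac\beta4\,\E_N|k|^2\le\log\E_Ne^{\beta|k|^2/4}\le\log\det\big(1+A_s[\eps-\tfrac\beta4k^2]\big)-\log\pi_N\le CN .
\]
So $\E_N(\fm,k^2)\le C$. Since $\fm$ and $u$ both have mass $P$, it follows that
\[
\E_N|\hat\fm(t)-\hat u(t)|^2\le C\min(1,t^2).
\]
The left side tends to zero for each $t$, by \eqref{conc}. Now use \eqref{D} and dominated convergence.

{\em Step 4.} We have $(\fm,\kappa*\fm)=2(\fm,\kappa*u)-(u,\kappa*u)-D(\fm-u)$. By \eqref{YY} the exponent in \eqref{det} therefore equals
\[
-\sum_j\eps(k_j)-N\mu-\frac{(u,\kappa*u)}{2s}-\frac{D(\fm-u)}{2s}+R_N .
\]
With $J=\exp\big(R_N-\frac1{2s}D(\fm-u)\big)$ this gives
\[
\cZ_N(P)=e^{-N\mu-(u,\kappa*u)/(2s)}\,\det(1+A)\,\pi_N\,\E_NJ,\qquad d\mathcal G_N=\frac J{\E_NJ}\,d\mathbb P_N .
\]
We have $J\le e^{P^2}$, and $\E_NJ\ge e^{-o(N)}$ by Jensen's inequality and Step 3. The first claim follows from Lemma \ref{szego}, Step 2 and \eqref{Fvalue}. The density of $\mathcal G_N$ with respect to $\mathbb P_N$ is at most $e^{o(N)}$, so \eqref{conc} holds for $\mathcal G_N$ too. This proves the second claim. \qed

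\section{Asymptotics for slowly varying pressure}\label{slow}

{\em Formulas in terms of loops.} Let $W$ be the law of a Brownian bridge on $[0,\beta]$ minus its time average. It is a Gaussian measure on continuous $\beta$-periodic functions of mean zero and is invariant under time shifts. If $V$ is the potential of $H_N$, the Feynman--Kac formula reads
\begin{equation}\label{FK}
K(q,q')=\frac{e^{-|q-q'|^2/(2\beta)}}{(2\pi\beta)^{N/2}}\int\exp\Big(-\int_0^\beta V\big((1-\tfrac t\beta)q+\tfrac t\beta q'+\omega(t)-\omega(0)\big)dt\Big)dW^{\otimes N}(\omega).
\end{equation}
With indices modulo $N$, put $d_j=\omega_j-\omega_{j+1}$ and
\[
a_j=\log\Big(\frac1\beta\int_0^\beta e^{d_j}dt\Big),\qquad b_j=e^{d_j(0)-a_j},\qquad c_{j,m}=\frac{e^{-a_j}}\beta\int_0^\beta\big(1-\tfrac t\beta\big)^me^{d_j}dt .
\]
The function $a_j$ is convex in $\omega$, and $a_j\ge0$ by Jensen's inequality. Also $0\le c_{j,m}\le1$. For $q'=q$ we use the variables
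\[
r_j=q_{j+1}-q_j+d_j(0),\qquad U_j=\beta e^{a_j-r_j}.
\]
In these variables the exponent in \eqref{FK} is $-\sum_jU_j$, and $\sum_jr_j=N\ell$. The same formulas hold for $K^o$, with $U_N=0$ and no constraint on $r_1,\dots,r_{N-1}$.

By Lemma \ref{local}, $Q_n$ is the sum of the shifts of one differential operator involving a bounded number of sites. Apply it to \eqref{FK} and put $q'=q$. The coefficients of the operator are polynomials in $e^{q_j-q_{j+1}}=U_jb_j/\beta$, and derivatives of the exponent produce the factors $U_jc_{j,m}$. So there is a polynomial $\Xi$ in finitely many of the $U_i,b_i,c_{i,m}$, independent of $N$, whose shifts $\Xi_j$ satisfy
\begin{equation}\label{FKQ}
(Q_nK)(q,q)=(2\pi\beta)^{-N/2}\int e^{-\sum U_j}\sum_j\Xi_j\ dW^{\otimes N}
\end{equation}
for large $N$. With $U_N=0$ this also holds for $Q_n^oK^o$.

Finally, for $P>0$ and fixed $\omega$,
\begin{equation}\label{gamma}
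e^{-U_j-Pr_j}\,dr_j=\Gamma(P)\beta^{-P}e^{-Pa_j}\,\gamma_P(dU_j),\qquad\gamma_P(dU)=\frac{U^{P-1}e^{-U}}{\Gamma(P)}\,dU .
\end{equation}
This leads us to the probability measures
\[
\nu_{\bP,Y}=\frac1{\zeta(\bP,Y)}\exp\Big(-\sum_jP_ja_j+Y\Big)\,W^{\otimes N},
\]
where $\bP\in[0,\infty)^N$ and $Y$ is a continuous linear functional of the loops. We write $\E_{\bP,Y}$ for the expectation, and omit $Y$ when it is zero. When the $U_j$ occur under $\E_{\bP,Y}$, they are independent of each other and of the loops, with laws $\gamma_{P_j}$, where $\gamma_0=\delta_0$.

\medskip

{\em Estimates.} For a function $G$ of the loops, let $\|\partial_jG\|$ be the norm of its derivative in $\omega_j$, as a functional on continuous functions with the supremum norm. Put $\|Y\|^2=\sum_j\|\partial_jY\|^2$. The density of $\nu_{\bP,Y}$ with respect to $W^{\otimes N}$ is log-concave. The Brascamp--Lieb inequality \cite{BL}, extended to loops by finite dimensional approximation, thus bounds the variance of $G$ by the mean square of its Cameron--Martin gradient. The Cameron--Martin norm of $W$ is $\|h'\|_{L^2}$, and $\|h\|_\infty\le\sqrt\beta\,\|h'\|_{L^2}$ for $h$ of mean zero. Hence, for all $\bP$ and $Y$,
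\begin{equation}\label{BL}
\Var_{\bP,Y}G\le\beta\sum_j\E_{\bP,Y}\|\partial_jG\|^2 .
\end{equation}

A {\em local observable} is a polynomial $X$ in finitely many of the $a_i,b_i,c_{i,m}$. Its shifts are denoted by $X_j$.

\begin{lemma}\label{var}
{\rm(i)} $0\le\log\zeta(\bP,Y)-\log\zeta(\bP,0)\le\frac\beta2\|Y\|^2$.

{\rm(ii)} Let $X$ be a local observable, $G=\sum_jw_jX_j$ with $|w_j|\le1$, and $\|Y\|\le C_0$. Then
\[
\E_{\bP,Y}|X_j|\le C,\qquad\Var_{\bP,Y}G\le CN,\qquad|\E_{\bP,Y}G-\E_{\bP'}G|\le C\sqrt N\big(|\bP-\bP'|+\|Y\|\big).
\]
Here $|\cdot|$ is the Euclidean norm and $C$ depends only on $X$, $\beta$ and $C_0$.
\end{lemma}

\proof (i) The measure $\nu_\bP$ is invariant under time shifts. So $\E_\bP\,\omega_j(t)$ does not depend on $t$, and it vanishes because $\omega_j$ has mean zero. The function $\tau\mapsto\log\zeta(\bP,\tau Y)$ therefore has derivative zero at $\tau=0$. By \eqref{BL} its second derivative lies in $[0,\beta\|Y\|^2]$.

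(ii) By (i), $\E_{\bP,Y}e^{Y'}\le\exp(\frac\beta2\|Y+Y'\|^2)$ for linear $Y'$. Taking $Y'=m\,d_j(t)$ we see that all moments of $b_j$, as well as $\E_{\bP,Y}e^{a_j}$, are bounded. Moreover
\[
\|\partial_ia_j\|\le1,\qquad\|\partial_ib_j\|\le2b_j,\qquad\|\partial_ic_{j,m}\|\le2,
\]
and these derivatives vanish unless $i\in\{j,j+1\}$. So all moments of $X_j$ and $\|\partial_iX_j\|$ are bounded. Together with \eqref{BL} this gives the first two estimates.

Along the segment from $(\bP',0)$ to $(\bP,Y)$, the derivative of the expectation of $G$ is its covariance with $Y-\sum_j(P_j-P_j')a_j$. By \eqref{BL} this function has variance at most $C(|\bP-\bP'|^2+\|Y\|^2)$. The Cauchy--Schwarz inequality gives the third estimate. \qed

Let $m_N(X,P)$ be the expectation of $\sum_jX_j$ when all $P_j=P$ and $Y=0$, and let $\zeta_N(P)$ be the corresponding normalization.

\begin{lemma}\label{loceq}
For every local observable $X$ there is a bounded Lipschitz function $P\mapsto\overline X(P)$ on $[0,\infty)$ such that, locally uniformly in $P$,
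\begin{equation}\label{hom}
m_N(X,P)=N\overline X(P)+O(\sqrt N).
\end{equation}
If $p\ge0$ and $w$ are Lipschitz functions on $[0,1]$, $P_j=p(j/N)$, and $\|Y\|$ is bounded in $N$, then
\begin{equation}\label{inhom}
\frac1N\sum_jw(j/N)\,\E_{\bP,Y}X_j\to\int_0^1w(x)\,\overline X(p(x))\,dx .
\end{equation}
\end{lemma}

\proof Fix a large integer $L$. Divide the ring into blocks of $L$ sites and one shorter remainder. Define $\bP'$ by setting $P_j'=0$ on bonds between blocks and freezing $p$ at a point $x_\alpha$ within each block $\alpha$. Then
\[
|\bP-\bP'|^2\le C(N/L+1+L^2/N).
\]
Under $\nu_{\bP'}$ the blocks are independent. Each full block is a homogeneous ring of $L$ sites in which one $P_j$ has been replaced by zero. By Lemma \ref{var}(ii) this replacement changes the expectation of $\sum X_j$ in the block by $O(\sqrt L)$. The $O(N/L)$ terms $X_j$ which meet two blocks have bounded expectation. Applying Lemma \ref{var}(ii) to $\bP$ and $\bP'$, we find that the left side of \eqref{inhom} equals
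\begin{equation}\label{blocks}
\frac1N\sum_\alpha w(x_\alpha)\,m_L(X,p(x_\alpha))+O(L^{-1/2})+o(1)
\end{equation}
as $N\to\infty$, with a constant independent of $L$.

For constant $p=P$ and $w=1$ this says that
\[
\limsup_{N\to\infty}\Big|\frac{m_N(X,P)}N-\frac{m_L(X,P)}L\Big|\le CL^{-1/2}.
\]
So the limit $\overline X(P)$ exists and \eqref{hom} holds. It is bounded and Lipschitz by Lemma \ref{var}(ii). Inserting \eqref{hom} into \eqref{blocks} and letting $N\to\infty$ and then $L\to\infty$ gives \eqref{inhom}. \qed

{\em Free energy and charges.} Let $\bar a$ be the function $\overline X$ for $X=a_1$. It is nonincreasing, since $\partial_Pm_N(a_1,P)=-\Var\sum_ja_j$. Define
\[
g(P)=\frac12\log(2\pi\beta)-\log\Gamma(P)+P\log\beta+\int_0^P\bar a(p)\,dp .
\]
Then $g'(P)=\log\beta-\psi(P)+\bar a(P)$ is a continuous decreasing bijection from $(0,\infty)$ to $\R$.

The moments of $\gamma_P$ are polynomials in $P$. Averaging $\Xi_j$ over the $U_i$ thus gives a finite sum of local observables, with coefficients that are polynomials in the nearby $P_i$. Set all these $P_i$ equal to $P$ and replace each local observable $X$ by $\overline X(P)$. We call the resulting continuous function $e_n(P)$.

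\begin{proposition}\label{propR}
Let $P>0$ and $s=P/N$. As $N\to\infty$,
\[
s\log\cZ_N(P)\to-\int_0^Pg(p)\,dp,\qquad\int s\sum_jk_j^n\,d\mathcal G_N\to\int_0^Pe_n(p)\,dp .
\]
\end{proposition}

\proof Put $P_j=P(1-j/N)$, so that $P_N=0$. In \eqref{ramp} use $q_1$ and the differences $q_{j+1}-q_j$ as variables. The integral over $q_1$ gives $\Gamma(P)$. The remaining weight is $\exp(-\sum_{j<N}P_jr_j+Y)$, where
\[
Y=\sum_{j<N}P_jd_j(0)=P\omega_1(0)-s\sum_{j=1}^N\omega_j(0),\qquad\|Y\|^2\le2P^2 .
\]
By \eqref{FK} and \eqref{gamma},
\[
\cZ_N(P)=\Gamma(P)\,(2\pi\beta)^{-N/2}\,\zeta(\bP,Y)\prod_{j<N}\Gamma(P_j)\beta^{-P_j}.
\]
By Lemma \ref{var}(i), \eqref{inhom} and bounded convergence,
\[
\frac1N\log\zeta(\bP,Y)=-\int_0^1\frac1N\sum_jP_j\,\E_{\tau\bP}\,a_j\ d\tau+O(N^{-1})\to-\int_0^1\int_0^{Px}\bar a(p)\,dp\,dx .
\]
The Riemann sums of $\log\Gamma(Px)$ converge, as this function is integrable and is monotone near $x=0$. This proves the first claim.

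In the same way \eqref{FKQ} shows that the left side of \eqref{rampQ} equals $\sum_j\E_{\bP,Y}\Xi_j$. Average over the $U_i$. Except for boundedly many $j$ near the ends, the $P_i$ which occur in the $j$th term equal $P_j+O(N^{-1})$. So \eqref{inhom} gives the second claim. \qed

\begin{proposition}\label{propP}
Let $\ell=g'(P)$. Then
\[
-\log Z_N(\beta,\ell)=N\big(g(P)-P\ell\big)+O(\log N),\qquad\langle Q_n\rangle_N=Ne_n(P)+O(\sqrt N).
\]
\end{proposition}

\proof Let $\E$ denote the expectation with all $P_j=P$ and $Y=0$. Let $f_N$ be the density of
\[
R=\sum_jr_j=N\log\beta+\sum_ja_j-\sum_j\log U_j .
\]
The surface measure on $\sum q_j=0$ is $N^{-1/2}dr_1\cdots dr_{N-1}$, and the center of mass contributes $(2\pi\beta)^{-1/2}$ to $K(q,q)$. Hence \eqref{FK}, \eqref{FKQ} and \eqref{gamma} give
\begin{align}
Z_N(\beta,\ell)&=N^{-1/2}(2\pi\beta)^{-(N-1)/2}\,\Gamma(P)^N\beta^{-NP}\zeta_N(P)\,e^{NP\ell}f_N(N\ell),\label{Zper}\\
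\langle Q_n\rangle_N&=\E\Big(\sum_j\Xi_j\ \Big|\ R=N\ell\Big).\label{Qper}
\end{align}

The variables $-\log U_j$ are independent, with a bounded density, mean $-\psi(P)$ and finite variance. By the local central limit theorem \cite[XV.5]{Fe}, the density $h_M$ of a sum of $M$ of them is at most $CM^{-1/2}$. For every $\Theta$ and large $M$ it is at least $c_\Theta M^{-1/2}$ within distance $\Theta\sqrt M$ of $-M\psi(P)$. Since $\ell=g'(P)$,
\[
f_N(N\ell)=\E\,h_N\Big(-N\psi(P)+N\bar a(P)-\sum_ja_j\Big).
\]
By \eqref{hom} and Lemma \ref{var}(ii), $\E(\sum_ja_j-N\bar a(P))^2\le CN$. Chebyshev's inequality yields, for large $N$,
\begin{equation}\label{llt}
cN^{-1/2}\le f_N(N\ell)\le CN^{-1/2}.
\end{equation}

By \eqref{hom}, $N^{-1}\log\zeta_N(P)\to-\int_0^P\bar a$. Since $\partial_{P_j}\log\zeta=-\E_\bP\,a_j$ is bounded, removing a bond changes $\log\zeta$ by $O(1)$. Thus $|\log\zeta_{2N}-2\log\zeta_N|\le C$, and iterating this gives
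\[
\log\zeta_N(P)=-N\int_0^P\bar a(p)\,dp+O(1).
\]
With \eqref{Zper} and \eqref{llt} this proves the first claim.

Let $G\ge0$ be a function which does not involve $M\ge N/4$ of the $U_j$. Integrating over these variables first, we get
\[
\E(G\mid R=N\ell)\le\frac{\sup h_M}{f_N(N\ell)}\,\E G\le C\,\E G .
\]
Split $\sum_j\Xi_j=G_1+G_2$ into the sums over two halves of the ring. Given the loops, the $\Xi_j$ have finite range of dependence, and their conditional means are local observables. So $\Var G_i\le CN$ by Lemma \ref{var}(ii). Taking $G=|G_i-\E G_i|$ in the last display, we see that \eqref{Qper} differs from $\E\sum_j\Xi_j$ by $O(\sqrt N)$. The second claim now follows from \eqref{hom}. \qed

\section{End of proof of Theorems \ref{thmF} and \ref{thmQ}}\label{end}

{\it Proof of Theorem \ref{thmF}.} Propositions \ref{propS} and \ref{propR} compute the same limit. Hence
\[
F(P)=\int_0^Pg(p)\,dp\qquad\text{for all }P>0,
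\]
and $F'=g$. For $\tau>0$ we have $F(\tau P)\le\cF(\tau u_P)$, with equality at $\tau=1$. The derivatives of the two sides at $\tau=1$ therefore agree. Since $\Phi'(u_P)=-\eps_P$, this gives
\[
Pg(P)=\int\Big(\frac\beta2k^2-\eps_P-\kappa*u_P\Big)u_P\,dk=P\mu(P).
\]
So $\mu=g$, and $\mu'$ is a decreasing bijection from $(0,\infty)$ to $\R$. Given $\ell$, choose $P$ with $\mu'(P)=\ell$. The theorem follows from Propositions \ref{propYY}, \ref{dual} and \ref{propP}. \qed

{\it Proof of Theorem \ref{thmQ}.} By Proposition \ref{propS}, the expectation of the measure $s\sum_j\delta_{k_j}$ under $\mathcal G_N$ converges weakly to $u_P\,dk$. By Proposition \ref{propR} each of its even moments is bounded in $N$. So all its moments converge to those of $u_P$, and
\[
\int_0^Pe_n(p)\,dp=\int k^nu_P\,dk\qquad\text{for all }P>0 .
\]
Differentiating and using \eqref{deriv}, we find $e_n(P)=\int k^n\rho_P\,dk$. For $\mu'(P)=\ell$, the function $\rho_P$ is the root density of the minimizer in Theorem \ref{thmF}. Proposition \ref{propP} completes the proof. \qed

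\section{The ground state}\label{ground}

For the filling $\vartheta=1_{[-B,B]}$ we denote $\rho_\vartheta$ and $\ell_\vartheta$ by $\rho^B$ and $\ell^B$. By Lemma \ref{linear}, the equations \eqref{Suth} are solvable iff $\ell=\ell^B$. The solution is then $\rho^B$. It is continuous and positive on $[-B,B]$ and is part of a Bethe pair with $\rho^h=0$ on this interval.

\begin{lemma}\label{bij}
The map $B\mapsto\ell^B$ is a decreasing bijection from $(0,\infty)$ to $\R$.
\end{lemma}

\proof It is continuous by Lemma \ref{linear}(iii). By Lemma \ref{linear}(ii), $\ell^B$ is the minimum of $2\pi\int\rho^2-(\rho,\kappa*\rho)$ over functions of unit mass on $[-B,B]$. The minimizer is unique and positive on the whole interval, so $\ell^B$ is strictly decreasing. We have $\ell^B\ge\pi/B-\max_{|k|\le2B}\kappa$, which tends to $+\infty$ as $B\to0$. Testing with a constant gives $\ell^B\le C-2\log B$ for $B\ge1$. \qed

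\begin{proposition}\label{sea}
Every Bethe pair of stretch $\ell^B$ satisfies $\cE(\rho)\ge\cE(\rho^B)$.
\end{proposition}

\proof By Lemma \ref{linear}(i), for each $m\in\R$ there is a unique pair $(u,\mu)$ with
\[
2\pi u=1_{[-B,B]}\Big(\mu+\kappa*u-\frac{k^2}2\Big),\qquad\int u\,dk=m .
\]
The function $u$ is even, and it is continuous on $[-B,B]$. Changing $m$ adds a multiple of $\rho^B$ to it. As $\rho^B(B)>0$, we can choose $m$ so that $u(\pm B)=0$. Put
\[
\eps=\frac{k^2}2-\mu-\kappa*u,\qquad\eta=\eps+2\pi u .
\]
Then $\eps$ is even and $C^1$, $\eps=-2\pi u$ on $[-B,B]$, and $\eta=\eps\,1_{|k|>B}$.

We claim that $\eps$ is nondecreasing on $[0,\infty)$. The function $\eta-k^2/2$ is Lipschitz and of logarithmic growth, and \eqref{chi} gives
\[
\eps-\frac{k^2}2=\chi*\Big(\eta-\frac{k^2}2\Big).
\]
For $k,k'>0$ let $\chi_-(k,k')=\chi(k-k')-\chi(k+k')$. This kernel is positive, and
\[
\int_0^\infty\chi_-(k,k')\,dk'<1,\qquad\int_0^\infty\chi_-(k,k')\,k'\,dk'=k .
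\]
Differentiating the equation for $\eps$ and using that $\eta'$ is odd, we obtain
\[
\eps'(k)=\int_B^\infty\chi_-(k,k')\,\eps'(k')\,dk',\qquad k>0 .
\]
Now $\eps'(0)=0$ and $\eps'(k)\to\infty$ as $k\to\infty$. If $\eps'$ took a negative value on $(0,\infty)$, it would have a negative minimum there. At that point the right side would be strictly larger than the left side. This proves the claim. Since $\eps(B)=0$, it follows that $u\ge0$ and $\eta\ge0$.

For any Bethe pair of stretch $\ell=\ell^B$ we have, by \eqref{pair},
\[
\cE(\rho)=(\rho,\eps+\mu+\kappa*u)=\mu-m\ell+(\rho,\eta)+2\pi(\rho^h,u)\ge\mu-m\ell .
\]
For the pair belonging to $\rho^B$ both $(\rho,\eta)$ and $(\rho^h,u)$ vanish. \qed

{\it Proof of Theorem \ref{thmG}.} The statements about \eqref{Suth} follow from Lemma \ref{bij}. Let $\ell=\ell^B$ and $e=\cE(\rho^B)$, and let $\phi(\beta)$ be the minimum of $\beta\cE-\cS$ over Bethe pairs of stretch $\ell$. For $\beta>1$ write $\beta\cE-\cS=(\beta-1)\cE+(\cE-\cS)$. Proposition \ref{sea} and $\cS\ge0$ give
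\[
(\beta-1)e+\phi(1)\le\phi(\beta)\le\beta e .
\]
Hence $\phi(\beta)/\beta\to e$ as $\beta\to\infty$. On the other hand,
\[
e^{-\beta E_N(\ell)}\le Z_N(\beta,\ell)\le e^{-(\beta-1)E_N(\ell)}Z_N(1,\ell).
\]
By Theorem \ref{thmF} this implies
\[
\frac{\phi(\beta)}\beta\le\liminf_{N\to\infty}\frac{E_N(\ell)}N\le\limsup_{N\to\infty}\frac{E_N(\ell)}N\le\frac{\phi(\beta)-\phi(1)}{\beta-1}.
\]
Letting $\beta\to\infty$ completes the proof. \qed

\appendix

\section{Auxiliary lemmas}\label{aux}

This appendix proves two statements of a standard kind that were used in Sections \ref{bethe} and \ref{slow}.

\begin{lemma}\label{exist}
For every $P>0$ the infimum $F(P)$ is attained, and every minimizer is the function $u$ of a solution of \eqref{YY}.
\end{lemma}

\proof By \eqref{young}, the function $I(k,y)=\Phi(y)+\frac\beta4k^2y+\Lambda(\frac\beta4k^2)$ is nonnegative. It is convex in $y$ and grows superlinearly as $y\to\infty$, uniformly in $k$. Since $\kappa(k-k')\le C+2\log(2+|k|)+2\log(2+|k'|)$,
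\[
\cF(u)\ge\int I(k,u(k))\,dk+\frac\beta8\int k^2u\,dk-C .
\]
A minimizing sequence is therefore uniformly integrable and has bounded second moments. A subsequence converges weakly in $L^1$ to some $u\ge0$ of mass $P$. Along it the term $(u,\kappa*u)$ converges, because $\kappa$ is continuous and of logarithmic growth. The remaining part of $\cF$ is weakly lower semicontinuous by convexity and Fatou's lemma. So $u$ is a minimizer.

Let $u$ be any minimizer and $\mathcal L(u')=\int\big((\frac\beta2k^2-\kappa*u)u'+\Phi(u')\big)dk$. For a competitor $u'$ and $0<\tau<1$, the convexity of $\Phi$ gives
\[
0\le\cF(u+\tau(u'-u))-\cF(u)\le\tau\big(\mathcal L(u')-\mathcal L(u)\big)+O(\tau^2).
\]
So $u$ minimizes $\mathcal L$. Choose $\mu$ such that, with $\eps=\frac\beta2k^2-\mu-\kappa*u$, the function $\frac1{2\pi}\log(1+e^{-\eps})$ has mass $P$. By \eqref{young} this function is the only minimizer of $\mathcal L$, and hence it equals $u$. \qed

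\begin{lemma}\label{local}
For every $n$ there is a noncommutative polynomial in the operators $p_i$ and $e^{q_i-q_{i+1}}$ of $n$ consecutive sites such that, for all $N>2n$, the charge $Q_n$ is the sum of its $N$ shifts. The charge $Q_n^o$ is obtained from this sum by replacing $e^{q_N-q_{N+1}}$ by zero.
\end{lemma}

\proof Give the site $j$ the weight $-p_j/\lambda$ and the bond $\{j,j+1\}$ the weight $-e^{q_j-q_{j+1}}/\lambda^2$, and call both kinds of objects pieces. By \eqref{transfer}, $\lambda^{-N}t_N$ is the sum, over all collections of disjoint pieces, of the product of their weights. Weights of disjoint pieces commute.

Multiply each weight by its own scalar formal variable. Suppose that the pieces with nonzero variables split into two families with no site in common. Then the sum factors into two commuting series, and its logarithm is the sum of their logarithms. A monomial in the formal variables can therefore occur in the logarithm only if its pieces form a connected set. At order $\lambda^{-n}$ such a set covers an interval of at most $n$ sites. Its coefficient depends only on the pieces involved and not on $N$. Group the terms by the left end of the interval and set the variables equal to one. For $Q_n^o$, set the variable of the bond $\{N,1\}$ equal to zero instead. \qed

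\end{document}
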